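# Tight inapproximability for the bandwidth of caterpillars

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study how well the bandwidth of an $n$-vertex graph can be approximated in polynomial time. For caterpillars, Feige and Talwar achieved the ratio $O(\log n/\log\log n)$. The best known lower bound, for caterpillars and for general graphs alike, was $\Omega(\sqrt{\log n/\log\log n})$, due to Dubey, Feige, and Unger.

We close the gap for caterpillars. Unless NP has subexponential-time algorithms, the ratio of Feige and Talwar is optimal up to a constant factor, even for maximum degree 3. Under the weaker assumption of Dubey et al., that NP is not contained in quasi-polynomial time, we exclude the ratio $(\log n)^{1-\varepsilon}$. We also show that approximation within any constant factor is W[1]-hard, with the bandwidth as the parameter.

The proofs adapt a topological reduction that Matoušek and Sidiropoulos devised for metric embeddings into $\mathbb R^d$, $d\ge3$. They do not use the PCP theorem.

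## 1 Introduction

A *layout* of a graph $G=(V,E)$ is an injective map $f\colon V\to\mathbb Z$. Its *bandwidth* is the maximum of $|f(u)-f(v)|$ over the edges $uv$, and $\mathrm{bw}(G)$ is the smallest bandwidth of a layout of $G$. A *caterpillar* is a tree in which some path, the *backbone*, contains all vertices of degree at least 3. The paths hanging from the backbone are called *hairs*, and they may have any length.

Computing the bandwidth is NP-hard [14], even for trees of maximum degree 3 [8] and for caterpillars [12]. Feige [6] found a polylogarithmic approximation for general graphs. For caterpillars, Feige and Talwar [7] gave a polynomial-time algorithm with ratio $O(\log n/\log\log n)$.

On the negative side, Unger [16] and Dubey, Feige, and Unger [4] showed that every constant ratio is NP-hard to achieve, already for caterpillars. The latter paper also excludes the ratio $c\sqrt{\log n/\log\log n}$ for some $c>0$, unless NP has quasi-polynomial-time algorithms. We know of no stronger lower bound, even for general graphs. So for caterpillars there remained a quadratic gap between the algorithm and the hardness result.

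**The right ratio for caterpillars.** We show that the algorithm has the correct order of magnitude.

**Theorem 1.1**

(i) *Suppose that $\mathrm{NP}\not\subseteq\bigcap_{\delta>0}\mathrm{DTIME}(2^{N^\delta})$. Then there is $c>0$ such that no polynomial-time algorithm approximates the bandwidth within a factor of $c\log n/\log\log n$, even for $n$-vertex caterpillars of maximum degree 3.*

(ii) *Suppose that $\mathrm{NP}\not\subseteq\mathrm{DTIME}(2^{(\log N)^{O(1)}})$. Then the same holds with the factor $(\log n)^{1-\varepsilon}$, for every fixed $\varepsilon>0$.*

The assumption in (i) follows from the Exponential Time Hypothesis (ETH). Under it, the best ratio for caterpillars is thus $\Theta(\log n/\log\log n)$. The assumption in (ii) is the one made in [4].

**A small optimum does not help.** Whether $\mathrm{bw}(G)\le b$ can be decided in time $n^{O(b)}$ [15]. Dregi and Lokshtanov [3] proved that under ETH this exponent cannot be reduced to $o(b)$, even for trees of pathwidth 2. Our reduction extends their lower bound from exact computation to approximation.

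**Theorem 1.2** *Let $C\ge1$ be fixed. Given a caterpillar $G$ of maximum degree 3 and an integer $b$, it is W[1]-hard, with parameter $b$, to distinguish $\mathrm{bw}(G)\le b$ from $\mathrm{bw}(G)>Cb$. Under ETH, this cannot be done in time $g(b)n^{o(b)}$ for any computable $g$.*

**Order in place of distance.** Our starting point is the work of Matoušek and Sidiropoulos [11] on low-distortion embeddings into $\mathbb R^d$. Their metric spaces consist of layers, each a discretized sphere. An embedding extends continuously to the spheres, and the images are disjoint and nested. This puts the layers in a linear order. A path joining two layers cannot pass a third one unless that layer has been punctured, and so paths and punctures impose constraints on the order. No distance has to be tight in this argument, which is why it survives large distortion.

Their reduction needs $d\ge3$, since in lower dimensions the punctures disconnect the layers. In a bandwidth layout, however, different parts of the graph may overlap, and the only question is how many vertices pile up. This allows us to use the same scheme on the line.

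Our layers are paths. Some stretches of a path are made heavy by attaching leaves, and the light stretches between them act as punctures. Other stretches carry smaller copies of the whole construction. Both kinds are placed in Cantor-like patterns. Some pairs of patterns can be interleaved, while for the other pairs every substantial overlap pushes a smaller copy under a heavy stretch.

If the input is unsatisfiable, then the ordering argument forces an overlap of the second kind. We repeat the argument inside the smaller copy, and after $t$ rounds we have $t$ heavy stretches over one point. Each round multiplies the size of the graph only by a polynomial in $t$ and the input size. This yields the ratio $\log n/\log\log n$.

Section 2 isolates the ordering argument, and Section 3 contains the recursive construction. In Section 4 we apply it to the reduction of [11], which already gives the factor $(\log n)^{1-\varepsilon}$ for general graphs. Sections 5 and 6 deal with caterpillars.

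**Related work.** *Algorithms.* Dunagan and Vempala [5] improved the ratio for general graphs to $O(\log^3n\sqrt{\log\log n})$. Gupta [9] obtained $O(\log^{2.5}n)$ for trees. For caterpillars, the result of [7] was preceded by an $O(\log n)$-approximation [10].

*Lower bounds.* Blache, Karpinski, and Wirtgen [1] proved hardness within small constant factors. Several of our ingredients have predecessors. Gadgets that force a backbone to turn appear in [8, 12]. Recursive amplification of a bandwidth gap, and the picture of keys sliding along a folded backbone, come from [16, 4]. Recursively built caterpillars also show that the bandwidth can exceed the local density lower bound by a factor of $\Omega(\log n/\log\log n)$; see [7]. The new element here is the simulation of order constraints in Section 3, which needs no control over how fast a layout traverses the backbone.

## 2 Conflict systems and an ordering lemma

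We write $[h]=\{1,\dots,h\}$. A *conflict system* consists of the following data.

- A connected graph $H$ with two distinguished vertices, the *terminals*, which may coincide.
- At most two pendant edges of $H$, called *walls*, whose leaf ends are not terminals. The other edges are *ordinary*, and there is at least one of them.
- A list of *channels* $(A_c,B_c)$, $c\in[h]$, where $A_c$ and $B_c$ are disjoint sets of ordinary edges. Every ordinary edge must lie in some $A_c$.

The last requirement can always be met by adding the *default channel*, in which $A_c$ consists of all ordinary edges and $B_c=\emptyset$.

Two edges *conflict* if one is in $A_c$ and the other in $B_c$ for some $c$, or if one is a wall and the other is ordinary.

We use two notions of placing a system on the line, a strict one for satisfiable instances and a permissive one for the analysis of layouts.

A *folding of thickness $\kappa$* is a map $\varphi\colon V(H)\to\mathbb Z$ such that:

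- the ends of each edge go to consecutive integers, so that the edge goes to a unit interval;
- the two terminals have the same image;
- each unit interval receives at most $\kappa$ edges, no two of which conflict.

A *loose drawing* assigns to each edge $e$ a closed interval $I_e\subset\mathbb R$ of length at least 1, in such a way that:

- edges with a common vertex get intersecting intervals;
- if $e$ and $e'$ conflict, then $I_e\cap I_{e'}$ is empty or has length less than $\frac12$.

Given a loose drawing, we write $e\prec e'$ if $\max I_e<\min I_{e'}+\frac12$. The next lemma is our one-dimensional substitute for the nesting lemma of [11].

**Lemma 2.1 (Ordering lemma)** *The following hold in every loose drawing.*

(i) *If $e\prec e'\prec e''$, then $e\prec e''$ and $I_e\cap I_{e''}=\emptyset$. In particular, $e$ and $e''$ have no common vertex.*

(ii) *If $e$ and $e'$ conflict, then exactly one of $e\prec e'$ and $e'\prec e$ holds.*

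(iii) *Let $F$ be the edge set of a connected subgraph, and suppose that every edge of $F$ conflicts with $e$. Then either $e'\prec e$ for all $e'\in F$, or $e\prec e'$ for all $e'\in F$.*

**Proof.** In (i) we have
$$\max I_e<\min I_{e'}+\tfrac12\le\max I_{e'}-\tfrac12<\min I_{e''}.$$

In (ii), assume $\min I_e\le\min I_{e'}$. The interval $I_{e'}$ is too long to be contained in $I_e$. So the intersection is empty or equals $[\min I_{e'},\max I_e]$, and in both cases $e\prec e'$. By (i), the two relations cannot hold together.

For (iii), every edge of $F$ lies on one side of $e$ by (ii), and edges with a common vertex lie on the same side by (i). □

## 3 Hardness for conflict systems implies hardness for bandwidth

**Proposition 3.1** *Let a conflict system with $m$ edges and $h$ channels be given, together with integers $t,\kappa\ge1$. In time $(2mht\kappa)^{O(t\log(2h))}$ one can construct a graph $G$ with the following properties.*

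(i) *If the system has a folding of thickness $\kappa$, then $\mathrm{bw}(G)\le16t\kappa$.*

(ii) *If the system has no loose drawing, then $\mathrm{bw}(G)\ge t^2\kappa/5$.*

(iii) *If the ordinary edges form a path from one terminal to the other, then $G$ is a caterpillar.*

### 3.1 Patterns

We set
$$W:=t\kappa,\qquad \Lambda:=12\,tWmh .$$
We choose an even $q=O(\log(2h))$ and distinct sets $S_1,\dots,S_h\subset[q]$, each of size $q/2$ and each containing 1.

An *incidence* is a pair $(e,c)$ with $e\in A_c\cup B_c$. Its *scale set* is $S_c$ if $e\in A_c$, and $[q]\setminus S_c$ if $e\in B_c$. There are at most $mh$ incidences, and we give them distinct *symbols* $a(e,c)\in\{0,\dots,mh-1\}$.

We write the numbers $z\in\{0,\dots,\Lambda^{2q}-1\}$ in base $\Lambda$, as $z=\sum_j z_j\Lambda^j$. The *pattern* of an incidence $(e,c)$ with symbol $a$ and scale set $S$ is
$$Z(e,c):=\bigl\{z:\ z_{2i-2}\in\{a,\Lambda-1-a\}\text{ for all }i\in S\bigr\}.$$
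Every pattern is invariant under the reflection $z\mapsto\Lambda^{2q}-1-z$.

**Lemma 3.2** *The patterns of two distinct incidences are disjoint, unless the incidences are $(e,c)$ and $(e',c)$ with one edge in $A_c$ and the other in $B_c$.*

**Proof.** Since $mh\le\Lambda/2$, different symbols allow disjoint sets of digits. So it is enough to see that the two scale sets intersect.

The sets $S_c$ and $S_{c'}$ share the element 1. Their union therefore has fewer than $q$ elements, and their complements intersect as well. Finally, for $c\ne c'$ the set $S_c$ meets the complement of $S_{c'}$, because the two sets are distinct and have the same size. □

### 3.2 The construction

We define connected graphs $G_0,\dots,G_t$, each with two terminals, and we put $G:=G_t$. The graph $G_0$ is a single vertex, which serves as both terminals.

Let $\ell\ge1$, and set
$$\beta:=|V(G_{\ell-1})|,\qquad u:=\beta\Lambda^{2q}.$$
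The graph $G_\ell$ is made of *cells*. Each cell has two end vertices and is of one of three kinds.

- A *plain* cell is a path with $2\beta$ edges.
- A *heavy* cell is a plain cell with $W$ new leaves attached to each of its vertices.
- An *occupied* cell consists of a copy of $G_{\ell-1}$ and two paths with $\beta$ edges, one starting at each terminal of the copy. The free ends of these paths are the ends of the cell.

We replace each ordinary edge $e$ of $H$ by a chain of $\Lambda^{2q}$ cells, in which consecutive cells share an end vertex. The cells are numbered from 0, starting at either end of $e$. Cell number $z$ is

- occupied if $z\in Z(e,c)$ for some $c$ with $e\in A_c$,
- heavy if $z\in Z(e,c)$ for some $c$ with $e\in B_c$,
- plain otherwise.

By Lemma 3.2, the patterns belonging to one edge are disjoint, so this is well defined.

We replace each wall by $2W$ paths with $2u$ edges each. They start at the vertex where the wall was attached and are otherwise disjoint. The terminals of $G_\ell$ are those of $H$.

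We have $|V(G_\ell)|\le7mW\Lambda^{2q}\beta$. Hence $|V(G)|\le(7mW\Lambda^{2q})^t$, and the bound on the running time follows.

Part (iii) follows by induction on $\ell$. The path between the terminals of $G_\ell$ runs through all cells and along the backbones of all copies of $G_{\ell-1}$. The leaves of heavy cells and the paths of the walls are hairs attached to it.

### 3.3 A folding yields small bandwidth

A *bucket layout* of a graph is a map of its vertices to integers, called *buckets*, such that adjacent vertices go to equal or consecutive buckets. Its *load* is the largest number of vertices in one bucket. By listing the vertices bucket by bucket, we see that the bandwidth is at most twice the load.

**Proof of Proposition 3.1(i).** Let $\varphi$ be a folding of thickness $\kappa$. We show by induction that $G_\ell$ has a bucket layout of load at most $6W+2\kappa\ell$ in which both terminals are in the same bucket. For $\ell=0$ this is clear.

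For $\ell\ge1$, we magnify the folding by the factor $2u$. Each former unit interval is divided into $\Lambda^{2q}$ *slots* of length $2\beta$. Every chain of cells, and every path of a wall, runs along its interval at one bucket per edge. Thus each cell is laid over one slot.

The leaves of a heavy cell go to the bucket of their neighbor. In an occupied cell, we translate the layout of $G_{\ell-1}$ so that its terminals are in the middle bucket of the slot. Since $G_{\ell-1}$ is connected and has $\beta$ vertices, the copy uses only interior buckets of the slot.

Edges with the same unit interval do not conflict. By Lemma 3.2 and the reflection invariance of the patterns, each slot therefore receives at most one cell that is not plain. Also, the interval of a wall receives no cells.

A bucket belongs to at most two of the magnified intervals. So it contains at most $2\kappa$ vertices of the paths of the cells, not counting vertices of copies of $G_{\ell-1}$.

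If the bucket is interior to the slot of an occupied cell, then all its other vertices belong to one copy of $G_{\ell-1}$. There are at most $6W+2\kappa(\ell-1)$ of them. Any other bucket contains, in addition to the $2\kappa$ vertices, at most $2W$ leaves of heavy cells and at most $4W$ vertices of walls. This completes the induction.

For $\ell=t$ the load is at most $8W$, and so $\mathrm{bw}(G)\le16W$. □

### 3.4 Small bandwidth yields a loose drawing

We fix a layout $f$ of $G$ with bandwidth $b=\mathrm{bw}(G)$. For proving part (ii) we may assume $b\le tW$, and then $\Lambda\ge12b$.

The *trace* $\mathrm{tr}(X)$ of a connected subgraph $X$ is the smallest interval containing $f(V(X))$. It is the image of $X$ under the linear extension of $f$ to the edges. If $X$ has $p+1$ vertices, then the length of its trace is between $p$ and $bp$.

We now consider one copy of $G_\ell$ in $G$, where $\ell\ge1$, and we use the corresponding $\beta$ and $u$. A *block of level $j$* is the union of the cells with numbers
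$$s\Lambda^j,\ \dots,\ (s+1)\Lambda^j-1$$
in one chain, for some integer $s$, without the leaves of the heavy cells. It is connected, and it has between $2\beta\Lambda^j+1$ and $3\beta\Lambda^j$ vertices. Hence every block $X$ of level $j$ satisfies
$$2\beta\Lambda^j\le|\mathrm{tr}(X)|\le3b\beta\Lambda^j. \tag{1}$$
Consecutive blocks share a vertex, so the trace of a block is the union of the traces of its sub-blocks of any given level.

We assign an interval $I_e$ to each edge of $H$. For an ordinary edge, $I_e$ is the trace of its whole chain, regarded as a block of level $2q$.

Now let $e$ be a wall attached at $v$. Each of its $2W$ paths has a trace of length at least $2u$ that contains $f(v)$. This trace contains $[f(v)-u,f(v)]$ or $[f(v),f(v)+u]$. We let $I_e$ be one of these two intervals that lies in the traces of at least $W$ of the paths.

All the $I_e$ have length at least $u$, and edges with a common vertex have intersecting intervals.

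**Lemma 3.3** *Suppose that $e$ and $e'$ conflict and $|I_e\cap I_{e'}|\ge u/2$. Then our copy of $G_\ell$ contains a copy $G'$ of $G_{\ell-1}$ with the following property: for every $y\in\mathrm{tr}(G')$, at least $W$ vertices of $G_\ell$ outside $G'$ have images within distance $2b$ of $y$.*

**Proof.** First let $e\in A_c$ and $e'\in B_c$. We perform rounds $i=q,q-1,\dots,1$. Before round $i$ we have a block $P$ of $e$ and a block $Q$ of $e'$, both of level at least $2i$, and an interval $J$ such that
$$J\subseteq\mathrm{tr}(P)\cap\mathrm{tr}(Q),\qquad |J|\ge6b\beta\Lambda^{2i-1}.$$
Initially $P$ and $Q$ are the whole chains and $J=I_e\cap I_{e'}$. The bound on $|J|$ holds because $\Lambda\ge12b$.

In round $i$, the *active* block is $P$ if $i\in S_c$, and $Q$ otherwise. In the active block we choose a sub-block of level $2i-1$ whose trace contains the midpoint of $J$. By (1), this trace is contained in $J$.

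Within this sub-block we take the block $X$ of level $2i-2$ whose cells have digit $z_{2i-2}$ equal to the symbol of the active edge, that is, $a(e,c)$ or $a(e',c)$. We replace the active block by $X$, and $J$ by $\mathrm{tr}(X)$.

The new $J$ is contained in the old one, and hence also in the trace of the other block. By (1), its length is at least
$$2\beta\Lambda^{2i-2}\ge6b\beta\Lambda^{2i-3},$$
as the next round requires.

Since $1\in S_c$, the block $P$ is active in the last round, and it ends up as a single cell. The number of this cell lies in $Z(e,c)$, so the cell contains a copy $G'$ of $G_{\ell-1}$. All cells of the final $Q$ have numbers in $Z(e',c)$, so they are heavy. Moreover,
$$\mathrm{tr}(G')\subseteq\mathrm{tr}(P)\subseteq\mathrm{tr}(Q).$$
A point $y\in\mathrm{tr}(Q)$ is within distance $b$ of the image of a vertex of $Q$. That vertex has $W$ leaves, and their images are within distance $2b$ of $y$.

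Next, let $e'$ be a wall. We choose $c$ with $e\in A_c$, and we run the same procedure with $I_{e'}$ in place of $\mathrm{tr}(Q)$, skipping the rounds $i\notin S_c$. We obtain a copy $G'$ with $\mathrm{tr}(G')\subseteq I_{e'}$.

For $y\in I_{e'}$, at least $W$ paths of the wall have an edge whose trace contains $y$. From each such path we take the end of this edge that is farther from the start of the path. These $W$ vertices are distinct, they lie outside $G'$, and their images are within distance $b$ of $y$. □

**Proof of Proposition 3.1(ii).** We claim that for every copy of $G_\ell$ in $G$ there is a point $y$ in its trace such that at least $\ell W$ vertices of the copy have images within distance $2b$ of $y$. For $\ell=0$ there is nothing to prove.

Let $\ell\ge1$. The intervals $I_e$, scaled by $1/u$, cannot form a loose drawing. So some conflicting edges satisfy $|I_e\cap I_{e'}|\ge u/2$. We take $G'$ from Lemma 3.3 and apply the inductive hypothesis to it. This gives a point $y\in\mathrm{tr}(G')$ with $(\ell-1)W$ vertices of $G'$ nearby, and the lemma supplies $W$ more. The claim follows.

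For $\ell=t$, the injectivity of $f$ gives $tW\le4b+1\le5b$. Thus $b\ge t^2\kappa/5$. □

## 4 General graphs: a warm-up

Here we feed the reduction of [11, Section 5] into Proposition 3.1. This section is not needed later, but it shows the method in its simplest form.

An instance of NON-BETWEENNESS is a set $T$ of triples $(i,j,k)$ of distinct elements of $[N]$. We ask for a linear ordering of $[N]$ in which, for each triple, $i$ does not lie between $j$ and $k$. As observed in [11], the problem is NP-complete by a result of Opatrny [13].

**The reduction.** For each $i\in[N]$ we take an edge $\lambda_i=a_ia_i'$, the $i$th *layer*. For each $(i,j,k)\in T$ we join $a_j$ to $a_k$ by a new path with $2N$ edges, and we say that $i$ *guards* this path. To make the graph connected, we also join $a_1$ to every other $a_j$ by an unguarded path with $2N$ edges. Both terminals are $a_1$, and there are no walls.

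For each $i$ there is a channel with $A_i=\{\lambda_i\}$, where $B_i$ consists of the other layers and of the edges of all paths guarded by $i$. We add the default channel.

**An ordering yields a folding.** If $i$ has rank $r$ in a valid ordering, we map $a_i$ to $2r$ and $a_i'$ to $2r+1$. Each path goes straight from its start to its destination, and then spends its remaining steps oscillating on the last unit interval it crossed. It avoids the interval of its guard. The thickness is at most the number $m$ of edges.

**A loose drawing yields an ordering.** By Lemma 2.1(i) and (ii), $\prec$ orders the layers linearly. For $(i,j,k)\in T$, the path of this triple together with $\lambda_j$ and $\lambda_k$ is connected, and all these edges conflict with $\lambda_i$. By Lemma 2.1(iii), $\lambda_j$ and $\lambda_k$ lie on the same side of $\lambda_i$.

Proposition 3.1 with $\kappa=m$ now gives a gap of $t/80$ on graphs with $n\le(Nt)^{O(t\log N)}$ vertices. For $t=\lceil(\log N)^a\rceil$ with a constant $a$, the reduction takes quasi-polynomial time and the gap is $\Omega((\log n)^{a/(a+2)})$. Taking $a$ large, we obtain Theorem 1.1(ii) for general graphs, without a degree bound.

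## 5 A conflict system on a path

For the tight result we need a constant number of channels, and the ordinary edges must form a path. We will use the ordering lemma to make pieces of this path rigid, so that the only freedom left to them is a shift.

An instance of SHIFTS consists of integers $k,D\ge1$ and a list of $p$ triples $(i,j,\delta)$, where $i,j\in[k]$ are distinct and $\delta$ is an integer with $|\delta|\le D$. A *solution* is a vector $s\in\{0,\dots,D\}^k$ such that $s_i-s_j\ne\delta$ for every triple. The *size* of the instance is $k+D+p$.

**Proposition 5.1** *From an instance of SHIFTS one can construct, in time polynomial in its size, a conflict system with four channels whose ordinary edges form a path between the terminals, such that:*

(i) *If the instance has a solution, then the system has a folding of thickness $4k+4$.*

(ii) *If the system has a loose drawing, then the instance has a solution.*

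**The construction.** Let $K:=20D(p+1)$ and $R:=K+4D$. The path of ordinary edges consists of the following pieces, in this order:
$$\text{ruler},\ \text{connector},\ \text{key }1,\ \text{connector},\ \text{key }2,\ \dots,\ \text{key }k,\ \text{connector}.$$
The *ruler* has edges $r_1,\dots,r_R$. The $i$th *key* has edges $e_{i,1},\dots,e_{i,K}$. Each *connector* has $R$ edges. We attach a wall $r_0$ at the first vertex of the ruler and a wall $r_{R+1}$ at its last vertex.

The edges $r_x$, $1\le x\le R$, and $e_{i,x}$ get the *label* $x\bmod4$. Edges of connectors have no labels.

The first channel puts the edges with labels $0,1$ against those with labels $2,3$. The second puts even labels against odd labels. Thus any two edges with different labels conflict.

The third channel encodes the triples. If $(i,j,\delta)$ is the $\nu$th triple, we set $x_\nu:=20D\nu$, and we put
$$e_{i,x_\nu}\in A_3,\qquad e_{j,x_\nu+4\delta}\in B_3 .$$
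We call these two edges the *marks* of the triple. All marks are distinct, and none is the last edge of its key. The fourth channel is the default one.

**A solution yields a folding.** Let $s$ be a solution. We map $r_x$ to $[x-1,x]$ for $0\le x\le R+1$, and we map $e_{i,x}$ to $[x+4s_i-1,\,x+4s_i]$.

Each connector has to lead from a point $y\in[K,R]$ to a point $y'\in[0,4D]$. For the last connector we take $y'=0$, so that the terminals have the same image. Both $y$ and $y'$ are multiples of 4, and hence $R-(y-y')=2\rho$ for an integer $\rho$ with $0\le\rho\le4D$. The connector goes straight to $y'$, then $\rho$ steps to the right, and then $\rho$ steps back. It stays in $[0,R]$ and uses each unit interval at most three times.

The thickness is at most $1+k+3(k+1)=4k+4$. The walls have their intervals to themselves, and labeled edges with the same interval have the same label.

It remains to check the third channel. The intervals of the marks of the $\nu$th triple have their right ends in $[x_\nu-4D,\,x_\nu+8D]$. So marks of different triples never get the same interval. The two marks of a triple $(i,j,\delta)$ get the same interval only if $s_i-s_j=\delta$, which is excluded. This proves (i).

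**A loose drawing yields a solution.** We proceed in four steps.

*The ruler is straight.* After reflecting the drawing if necessary, we have $r_0\prec r_1$. Any three consecutive edges among $r_0,\dots,r_{R+1}$ conflict pairwise.

Suppose that $r_{x-1}\prec r_x$ and also $r_{x+1}\prec r_x$. Then either $r_{x-1}\prec r_{x+1}\prec r_x$ or $r_{x+1}\prec r_{x-1}\prec r_x$. Both contradict Lemma 2.1(i), since $r_x$ has a common vertex with each of the other two edges. By induction,
$$r_0\prec r_1\prec\dots\prec r_{R+1}.$$
By Lemma 2.1(iii), every ordinary edge $e$ satisfies $r_0\prec e\prec r_{R+1}$.

*Every edge of a key has a position.* Let $e$ be such an edge. Let $x$ be the largest index such that $r_x$ conflicts with $e$ and $r_x\prec e$. Then $0\le x\le R$.

If $r_{x+1}$ conflicted with $e$, we would have $r_x\prec e\prec r_{x+1}$, contrary to Lemma 2.1(i). So $r_{x+1}$ is an ordinary edge with the same label as $e$. Then $r_{x+2}$ conflicts with $e$, and $e\prec r_{x+2}$ by the choice of $x$.

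We call $\pi(e):=x+1$ the *position* of $e$. It lies in $[R]$, it is congruent to the label of $e$ modulo 4, and
$$r_{\pi(e)-1}\prec e\prec r_{\pi(e)+1}. \tag{2}$$

*The keys are rigid.* Let $e^+$ be the successor of $e$ in its key. If the positions of $e$ and $e^+$ differed by at least 2, then (2) would give a ruler edge strictly between them in the order $\prec$. This is impossible by Lemma 2.1(i).

Since $\pi(e^+)\equiv\pi(e)+1\pmod4$, we get $\pi(e^+)=\pi(e)+1$. Therefore
$$\pi(e_{i,x})=x+4s_i$$
for some integers $s_i$. All positions lie in $[R]$, and so $0\le s_i\le D$.

*The shifts form a solution.* Suppose that $s_i-s_j=\delta$ for a triple $(i,j,\delta)$. Its two marks then have the same position $x$. They conflict, and we name them $e,e'$ so that $e\prec e'$.

The successor $e^+$ of $e$ has position $x+1$. Its label differs from that of $e'$, so $e^+$ and $e'$ conflict. Lemma 2.1(i) excludes $e\prec e'\prec e^+$, and hence $e^+\prec e'$. Now (2) gives
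$$r_x\prec e^+\prec e'\prec r_{x+1}.$$
This contradicts Lemma 2.1(i), because $r_x$ and $r_{x+1}$ have a common vertex. Proposition 5.1 is proved. □

## 6 Proofs of Theorems 1.1 and 1.2

We begin by reducing the degrees.

**Lemma 6.1** *From a caterpillar $G$ with $n\ge2$ vertices one can construct in polynomial time a caterpillar $G^*$ of maximum degree at most 3, with $O(n^2)$ vertices, such that*
$$\mathrm{bw}(G)/3\le\mathrm{bw}(G^*)\le50\,\mathrm{bw}(G).$$

**Proof.** We root $G$ at an end of its backbone, and we replace each vertex $v$ by a path $P_v=(v_0,\dots,v_{3n})$. For each child $w$ of $v$ we join $w_0$ to one of $v_{2n},\dots,v_{3n}$, using distinct vertices for distinct children. We use $v_{3n}$ for the child on the backbone, if there is one. If $v$ is not on the backbone, then it has at most one child, and we use $v_{3n}$ for it. The result is a caterpillar of maximum degree at most 3.

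Let $f$ be a layout of $G$ with bandwidth $b$. Then $g(v):=\lfloor f(v)/b\rfloor$ is a bucket layout of load at most $b$. For $0\le x\le n$ we put $v_{2n+x}$ in the bucket $ng(v)+x$.

We put $w_0$ in the bucket of the vertex to which it was joined, or in $ng(w)$ if $w$ is the root. This bucket is within distance $2n$ of $ng(w)$. The path $w_0,\dots,w_{2n}$ goes straight to $ng(w)$. It spends its remaining steps going away and back, and it pauses once if parity requires.

Thus $P_w$ stays within distance $2n$ of $ng(w)$ and has at most 5 vertices in each bucket. A given bucket is visited by paths $P_w$ with at most 5 values of $g(w)$. The load is at most $25b$, and so $\mathrm{bw}(G^*)\le50b$.

Conversely, let $f^*$ be a layout of $G^*$ with bandwidth $b^*$. We order the vertices $v$ of $G$ according to $f^*(v_0)$. For an edge $vv'$ of $G$ we have $|f^*(v_0)-f^*(v'_0)|\le(3n+1)b^*$. The paths $P_w$ of all vertices $w$ from $v$ to $v'$ in this order are therefore mapped into an interval of length $(9n+1)b^*$. Each of them has $3n+1$ vertices, so there are at most $3b^*$ such $w$. Hence $\mathrm{bw}(G)\le3b^*$. □

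Combining Proposition 5.1, Proposition 3.1 with $h=4$ and $\kappa=4k+4$, and Lemma 6.1, we obtain the following.

**Corollary 6.2** *Given an instance of SHIFTS of size $N$ with $k$ variables, and an integer $t\ge1$, one can construct in time $(Nt)^{O(t)}$ a caterpillar $G$ of maximum degree at most 3 such that, for $b:=800t(4k+4)$,*

- *if the instance has a solution, then $\mathrm{bw}(G)\le b$;*
- *otherwise, $\mathrm{bw}(G)\ge tb/12000$.*

**Proof of Theorem 1.1.** SHIFTS is NP-hard. Indeed, 3-coloring of a graph is the special case with $D=2$ and one triple $(i,j,0)$ for each edge $ij$.

For $t\le N$, the graph in Corollary 6.2 has $n$ vertices with
$$\log n\le c_1t\log N,$$
where $c_1\ge1$ is an absolute constant. A polynomial-time approximation algorithm whose ratio on this graph is less than $t/12000$ decides the instance in time $2^{O(t\log N)}$.

Under the assumption of (i), there is $\delta\in(0,1]$ such that SHIFTS cannot be decided in time $O(2^{N^\delta})$. We take $t:=\lceil N^{\delta/2}\rceil$, so that $t\log N=o(N^\delta)$. The function $x/\log x$ is increasing for large $x$, and so for large $N$ we have
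$$\frac{\log n}{\log\log n}\le\frac{c_1t\log N}{\log t}\le\frac{2c_1}{\delta}\,t .$$
Hence the ratio $c\log n/\log\log n$ cannot be achieved for any $c<\delta/(24000c_1)$.

For (ii), we take $t:=\lceil(\log N)^a\rceil$ with a constant $a>1/\varepsilon$. The running time is quasi-polynomial in $N$. We have $\log n=O(t^{1+1/a})$, and therefore $(\log n)^{1-\varepsilon}=o(t)$. □

**Proof of Theorem 1.2.** We reduce from the problem of finding a $k$-clique in a graph on the vertex set $[N]$, where $2\le k\le N$. This problem is W[1]-hard with parameter $k$. By a theorem of Chen et al. [2], under ETH it has no algorithm with running time $g(k)N^{o(k)}$ for computable $g$.

We use the standard encoding of vertices by a Sidon set. Let $\sigma(v):=v+2Nv^2$ and $D:=\sigma(N)$. For $v\ne v'$, the difference $\sigma(v)-\sigma(v')$ is nonzero and determines the ordered pair $(v,v')$. Indeed, its residue modulo $2N$ determines $v-v'$, and the remaining part then determines $v+v'$.

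We form an instance of SHIFTS with variables $s_0,\dots,s_k$. By forbidding all other differences, we require that

- $s_i-s_0\in\sigma([N])$ for all $i\in[k]$;
- for all distinct $i,j\in[k]$, we have $s_i-s_j=\sigma(v)-\sigma(v')$ for some edge $vv'$.

A clique $v_1,\dots,v_k$ gives the solution $s_0=0$, $s_i=\sigma(v_i)$. Conversely, a solution has $s_i=s_0+\sigma(v_i)$ for some vertices $v_i$, and the second requirement says that they form a clique.

The instance has size $N^{O(1)}$ and $k+1$ variables. We apply Corollary 6.2 with a constant $t>12000C$. The resulting caterpillar has $N^{O(1)}$ vertices, and $b=O(k)$. Both assertions of the theorem follow. □

**Remarks.** For constant $t$, Corollary 6.2 is a polynomial-time reduction. It thus gives a short proof of the theorem of [16, 4] that every constant ratio is NP-hard to achieve. We do not obtain an unbounded ratio from $\mathrm P\ne\mathrm{NP}$ alone, since every level of the recursion contains the whole input.

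Theorem 1.1 applies in particular to trees and to general graphs. For these classes, a polylogarithmic gap remains between our lower bound and the algorithms cited in the introduction.

## References

[1] G. Blache, M. Karpinski, and J. Wirtgen. On approximation intractability of the bandwidth problem. ECCC Report TR98-014, 1998.

[2] J. Chen, X. Huang, I. A. Kanj, and G. Xia. Strong computational lower bounds via parameterized complexity. *J. Comput. System Sci.* 72, 2006.

[3] M. S. Dregi and D. Lokshtanov. Parameterized complexity of bandwidth on trees. In *Proc. ICALP*, 2014.

[4] C. Dubey, U. Feige, and W. Unger. Hardness results for approximating the bandwidth. *J. Comput. System Sci.* 77, 2011.

[5] J. Dunagan and S. Vempala. On Euclidean embeddings and bandwidth minimization. In *Proc. RANDOM-APPROX*, 2001.

[6] U. Feige. Approximating the bandwidth via volume respecting embeddings. *J. Comput. System Sci.* 60, 2000.

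[7] U. Feige and K. Talwar. Approximating the bandwidth of caterpillars. *Algorithmica* 55, 2009.

[8] M. R. Garey, R. L. Graham, D. S. Johnson, and D. E. Knuth. Complexity results for bandwidth minimization. *SIAM J. Appl. Math.* 34, 1978.

[9] A. Gupta. Improved bandwidth approximation for trees and chordal graphs. *J. Algorithms* 40, 2001.

[10] J. Haralambides, F. Makedon, and B. Monien. Bandwidth minimization: an approximation algorithm for caterpillars. *Math. Systems Theory* 24, 1991.

[11] J. Matoušek and A. Sidiropoulos. Inapproximability for metric embeddings into $\mathbb R^d$. *Trans. Amer. Math. Soc.* 362, 2010. Section numbers refer to arXiv:0807.2472.

[12] B. Monien. The bandwidth minimization problem for caterpillars with hair length 3 is NP-complete. *SIAM J. Algebraic Discrete Methods* 7, 1986.

[13] J. Opatrny. Total ordering problem. *SIAM J. Comput.* 8, 1979.

[14] C. H. Papadimitriou. The NP-completeness of the bandwidth minimization problem. *Computing* 16, 1976.

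[15] J. B. Saxe. Dynamic-programming algorithms for recognizing small-bandwidth graphs in polynomial time. *SIAM J. Algebraic Discrete Methods* 1, 1980.

[16] W. Unger. The complexity of the approximation of the bandwidth problem. In *Proc. FOCS*, 1998.
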